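\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\shA}{\mathscr{A}}
\newcommand{\shF}{\mathscr{F}}
\newcommand{\shL}{\mathscr{L}}
\newcommand{\shN}{\mathscr{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gt}{\tilde{\mathfrak{g}}}
\newcommand{\gh}{\hat{\mathfrak{g}}}
\newcommand{\gb}{\bar{\mathfrak{g}}}
\newcommand{\fr}{\mathfrak}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Lie}{\operatorname{Lie}}
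\newcommand{\Pic}{\operatorname{Pic}}

\begin{document}

\title[The Borel--Remmert decomposition]{The Borel--Remmert decomposition in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in characteristic $p\geq 11$ every smooth projective variety with globally generated tangent sheaf is the product of a flag variety and a variety with free tangent sheaf. In particular, a Fano variety with globally generated tangent sheaf is a flag variety. There is no assumption on the dimension, the cohomology or the automorphism group scheme. The proof exploits that twisted forms of such Fano varieties over the field of Laurent series have rational points.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field $k$, and suppose that the tangent sheaf $\Theta_X$ is globally generated. Over the complex numbers vector fields can be integrated, so $X$ is homogeneous. By the theorem of Borel and Remmert \cite{BR} it is then the product of an abelian variety and a \emph{flag variety} $G/P$. Here $G$ is semisimple and $P$ is a smooth parabolic subgroup.

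In characteristic $p>0$ the first step breaks down. The space $H^0(X,\Theta_X)$ is the Lie algebra of a group scheme that may be non-reduced, and global generation only says that the Frobenius kernel is transitive on infinitesimal neighborhoods. A priori $X$ has no automorphisms at all, and the Lie algebra could be nilpotent, or simple of Cartan type.

Varieties that are already known to be homogeneous under a smooth group are well understood, by the work of Sancho de Salas \cite{Sa}; see \cite{BMS} for the current state of this theory. Without homogeneity, the main result is due to Kanemitsu and Watanabe \cite{KW}: if $\Theta_X$ is nef, there is a smooth fibration with Fano fibers whose base has numerically flat tangent sheaf. The Fano varieties that arise have been identified in low dimensions, compare \cite{TW}. We determine the structure in the globally generated case, in all dimensions:

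\begin{maintheorem}
(See Thm.\ \ref{main}.) Suppose $p\geq 11$. Every smooth projective variety $X$ with globally generated tangent sheaf is isomorphic to a product $G/P\times M$, where $G/P$ is a flag variety and $\Theta_M$ is free.
\end{maintheorem}

The heart of the matter is the Fano case, which is the globally generated case of the Campana--Peternell problem in positive characteristic:

\begin{maintheorem}
(See Thm.\ \ref{fano}.) Suppose $p\geq 11$. Let $X$ be a smooth Fano variety, and $\g\subset H^0(X,\Theta_X)$ be a restricted subalgebra that generates $\Theta_X$. Then $X=G/P$ for some semisimple group $G$ of adjoint type, with
$$
[\Lie(G),\Lie(G)]\subset \g\subset \Lie(G).
$$
\end{maintheorem}

Some restriction on $p$ is necessary, because the first theorem fails for $p=2$. Our method does not cover $p=3,5,7$. Whether $M$ must be an abelian variety is a separate question that we do not address; see \cite{MS} and \cite{RS}.

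The idea is to replace integration of vector fields by \emph{twisting}. A connection $\partial+\theta(t)$ with values in $\g$ and vanishing $p$-curvature defines a twisted form of $X$ over $k((t^p))$. If $X$ is Fano, this form has a rational point, by the theorem of Graber, Harris, Starr and de Jong (\cite{GHS}, \cite{dJS}). Since $X$ is proper, the polar part of $\theta$ must then lie in a stabilizer, up to a regular term. Suitable choices of $\theta$ force the stabilizers to be large. This rules out radicals, the Witt algebra, and finally all non-classical simple Lie algebras.

The use of \cite{GHS} to produce fixed points goes back to Koll\'ar (see \cite{De}), and \cite{KW} employs it for group schemes of order $p$. Twisted forms under infinitesimal group schemes, generic stabilizers, and the scarcity of transitive subalgebras in the Witt algebra were used by Schr\"oer and Tziolas \cite{ST} to restrict Lie algebras of vector fields. We also borrow Kostrikin's sandwich elements, and the familiar reduction of torus actions to subtori of codimension one. The classification of simple Lie algebras enters only through Theorem \ref{classification}.

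\medskip
The paper is organized as follows. Sections \ref{Transitive} and \ref{Invertible} collect facts on transitive actions and on invertible sheaves. In Section \ref{Twisted} we construct the twisted forms. They are applied to central extensions in Section \ref{Central}, and to $\sltwo$ and the Witt algebra in Section \ref{Small}. Section \ref{Filtrations} provides filtrations on the remaining non-classical algebras. The induction on the dimension occupies Sections \ref{Rank one} and \ref{Higher rank}, and the structure results follow in Section \ref{Structure}. Section \ref{Example} contains the example for $p=2$.

\section{Transitive actions}
\label{Transitive}

Except in the last section, $k$ is algebraically closed of characteristic $p\geq 11$. All Lie algebras are finite-dimensional. Homomorphisms between restricted Lie algebras respect the $p$-map, but ideals are restricted only if we say so.

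We use the following standard facts (\cite{SF}, Chapter 2 and \cite{St}, Chapter 1). A vector $s$ is \emph{toral} if $s^{[p]}=s$. A \emph{torus} is a commutative subalgebra spanned by toral vectors; it is generated by a single vector. Every vector $y$ has a Jordan decomposition, and we write $\fr t_y$ for the torus generated by its semisimple part. Toral vectors lift along surjections. The \emph{toral rank}, that is, the maximal dimension of a torus, is additive in extensions. If it vanishes, the Lie algebra is nilpotent. There are only finitely many restricted characters $\g\to k$, because they vanish on $p$-nilpotent vectors and take values in $\FF_p$ on toral ones. For toral $s$ we write $\g^s$ for the centralizer, and
$$
y^s=y-(\ad s)^{p-1}(y)
$$
for the component of $y$ in the first summand of $\g=\g^s\oplus[s,\g]$.

Toral vectors also lift along square-zero extensions of the base ring: if $s$ is any lift, then $s^{[p]}$ is a toral one. So the scheme of toral vectors in a bundle of restricted Lie algebras is smooth over the base. Its relative tangent space at $s$ is $[s,\g]$.

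Call $\g$ \emph{almost classical} if $\fr s\subset\g\subset\Lie(G)$, where $G$ is semisimple of adjoint type and $\fr s=[\Lie(G),\Lie(G)]$. We recall some properties valid for $p\geq 5$ (see \cite{Hu} and \cite{Se}). The algebra $\fr s$ is a direct sum of classical simple algebras, and $\Der(\fr s)=\Lie(G)$. Every torus of $\g$ lies in $\Lie(T)$ for some maximal torus $T\subset G$. Two roots are proportional on the span of the coroots only if they agree up to sign. Toral rank one occurs only for $\g=\sltwo$. Each ideal of $\g$ lies between a sum of simple factors of $\fr s$ and its derivation algebra, so it has no non-zero solvable ideal. Finally, $\g$ contains no \emph{sandwich}, that is, no $c\neq 0$ with $(\ad c)^2=0$.

Let $X$ be a smooth projective variety. An action $\g\to H^0(X,\Theta_X)$ is \emph{transitive} if $\g\otimes\O_X\to\Theta_X$ is surjective. The kernel is then a subbundle, whose fibers are the \emph{stabilizers} $\g_x$. It is stable under the diagonal action of $\g$. Note that if $W$ is a $\g$-module and $\shF\subset W\otimes\O_X$ is a stable subsheaf over some open set, then the constant sections of $\shF$ form a submodule, and so does the smallest $W'$ with $\shF\subset W'\otimes\O_X$. We refer to this as \emph{equivariance}.

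A transitive action is called \emph{standard} if the image $\g'\subset H^0(X,\Theta_X)$ is almost classical, and $x\mapsto\g'_x$ is an isomorphism from $X$ onto the variety $G/P$ of conjugates of $\g'\cap\Lie(P)$, for some smooth parabolic $P$. In this case every torus has a zero on $X$.

\begin{theorem}[Kanemitsu--Watanabe \cite{KW}]
\label{kw}
Suppose that $\Theta_X$ is nef.
\begin{enumerate}
\item There is a smooth contraction $X\to M$ with Fano fibers such that $\Theta_M$ is numerically flat.
\item If $X$ is Fano, it is separably rationally connected. Each extremal ray has a contraction, which is smooth, with Fano base and fibers.
\end{enumerate}
\end{theorem}

If $\g$ acts transitively on $X$, it acts transitively on $M$. Being globally generated and numerically flat, $\Theta_M$ is free. So a vector of $\g$ that has a zero acts trivially on $M$, and the kernel of $\g\to H^0(M,\Theta_M)$ is transitive on each fiber. All this applies to the zero scheme $X^{\fr t}$ of a torus $\fr t\subset\g$. Indeed, this scheme is smooth with tangent spaces $\Theta_X(x)^{\fr t}$, so the centralizer $\g^{\fr t}$ is transitive on each connected component.

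Consider the irreducible variety
$$
\Sigma=\{(x,y)\mid y\in\g_x\},\qquad \dim(\Sigma)=\dim(\g).
$$
Let $r$ be the maximum of the toral ranks of the stabilizers, and $\Sigma^\circ\subset\Sigma$ be the set where $\dim(\fr t_y)=r$.

\begin{lemma}
\label{constant}
The set $\Sigma^\circ$ is open and dense. For each restricted $\g$-module $W$, the dimension of $W^{\fr t_y}$ is constant on $\Sigma^\circ$.
\end{lemma}

\begin{proof}
The torus $\fr t_y$ is spanned by the $y^{[p]^i}$ with $i\geq\dim(\g)$. So $\Sigma^\circ$ is open, and the $\fr t_y$ form a bundle over it. Its toral vectors form a finite \'etale covering. Their eigenvalues on $W$ lie in $\FF_p$, so the weight multiplicities are locally constant.
\end{proof}

\section{Invertible sheaves}
\label{Invertible}

From now on until the end of Section \ref{Higher rank}, $X$ is a smooth Fano variety of dimension $n\geq 1$ with a transitive action of $\g$. Since $X$ is separably rationally connected, the sheaves $\Omega^1_X$, $\Omega^2_X$ and $F^*\Omega^1_X$ have no non-zero global sections, and $H^1(X,\O_X)=0$ by \cite{Go}. In particular $\Pic(X)$ is finitely generated, and we may \emph{fix a very ample sheaf $\shL$ whose class is not divisible by $p$}.

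Let $\shA$ be the sheaf of differential operators of order $\leq 1$ on $\shL$. Pulling back $H^0(X,\shA)\to H^0(X,\Theta_X)$, we get a central extension of restricted Lie algebras
$$
0\longrightarrow k\longrightarrow\gt\longrightarrow\g\longrightarrow 0
$$
that acts on $\shL$. The preimage $\gt_x$ of the stabilizer acts on the fiber $\shL(x)$ by a restricted character $\lambda_x$, with $\lambda_x(1)=1$. The subalgebras $\fr k_x=\Ker(\lambda_x)$ map isomorphically to $\g_x$. They are the fibers of the kernel of $\gt\otimes\O_X\to\shA$.

\begin{lemma}
\label{no linear form}
There is no linear form $\chi$ on $\gt$ that restricts to $\lambda_x$ for all $x$ in a dense subset of $X$.
\end{lemma}

\begin{proof}
Otherwise this holds for all $x$, and $y\mapsto y-\chi(y)$ induces a splitting $\Theta_X\to\shA$, in other words, a connection on $\shL$. Its curvature and $p$-curvature are sections of $\Omega_X^2$ and $F^*\Omega_X^1$, hence vanish. By Cartier descent (\cite{Ka}, Theorem 5.1), $\shL$ is a $p$-th power, contradiction.
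\end{proof}

Fix a simple $\gt$-submodule $V\subset H^0(X,\shL)$. Write $\gh\subset\End(V)$ for the image of $\gt$, and set
$$
\gb=\gh/k.
$$
This is a quotient of $\g$. For general $x$, evaluation $V\to\shL(x)$ is a non-zero map of $\gt_x$-modules. By continuity,
\begin{equation}
\label{eigenvalue}
\text{$\lambda_x(y)$ is an eigenvalue of $y$ on $V$, for all $y\in\gt_x$.}
\end{equation}
This holds for all points $x$, with values in any field.

\section{Twisted forms}
\label{Twisted}

Set $R=k[[t]]$, $K=k((t))$ and $\partial=d/dt$. For $\theta\in\g\otimes K$, the \emph{$p$-curvature} is the vector $\psi(\theta)=(\partial+\theta)^{[p]}$ in $\g\otimes K$. We call $\theta$ \emph{flat} if $\psi(\theta)=0$. In this case $\nabla=\partial+\ad\theta$ has $\nabla^p=0$. The operator
\begin{equation}
\label{projector}
D\longmapsto\sum_{i=0}^{p-1}\frac{(-t)^i}{i!}\nabla^i(D)
\end{equation}
projects onto the \emph{horizontal} vectors, and each $\nabla$-stable subspace is spanned by horizontal vectors. The $p$-map preserves horizontal vectors. If $D_i$ are commuting horizontal vectors and $\varphi_i\in K$, Jacobson's formula gives
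\begin{equation}
\label{curvature}
\psi\Big(\theta+\sum\varphi_iD_i\Big)=\sum\big(\varphi_i^pD_i^{[p]}+\partial^{p-1}(\varphi_i)D_i\big).
\end{equation}
Recall that $\partial^{p-1}(t^j)$ equals $-t^{j-p+1}$ if $j\equiv-1$ modulo $p$, and vanishes otherwise. So for toral $s$ and $p$-nilpotent $\xi$, the following are flat:
\begin{equation}
\label{flat examples}
t^{-1}s,\qquad (1+t)^{-1}s,\qquad \sum_{i\geq 0}t^{p^i-1}\xi^{[p]^i}.
\end{equation}

\begin{lemma}
\label{lifting}
Let $\g\to\fr q$ be a surjection, and $\theta\in\g\otimes K$ be flat, with image $\bar\theta$. Let $\bar D\in\fr q\otimes K$ be horizontal, and $\bar\omega$ be in the $K$-span of the $\bar D^{[p]^i}$, $i\geq 0$. If $\bar\theta+\bar\omega$ is flat, it has a flat lift to $\g\otimes K$.
\end{lemma}

\begin{proof}
Using \eqref{projector}, lift $\bar D$ to a horizontal vector $D$. The $K$-span $\fr c$ of the $D^{[p]^i}$ is commutative. By \eqref{curvature}, the map $\Psi(\omega)=\psi(\theta+\omega)$ on $\fr c$ is additive, with horizontal values. Let $\fr c_0$ be the kernel of $\fr c\to\fr q\otimes K$. Any lift $\omega\in\fr c$ of $\bar\omega$ has $\Psi(\omega)\in\fr c_0$. It thus suffices to show that each horizontal $b\in\fr c_0$ lies in $\Psi(\fr c_0)$.

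We have $\Psi(-t^{p-1}b)=b-t^{p(p-1)}b^{[p]}$. So we may replace $b$ by a $K^p$-multiple of a high $p$-power, and assume that the $p$-map is injective on the span of the $b^{[p]^i}$. Choose a horizontal basis $b_1,\ldots,b_d$ for this span, and write $\omega=\sum w_{jl}t^lb_j$ with unknowns $w_{jl}\in K^p$, $0\leq l<p$. The equation
$$
\omega^{[p]}-z^{p-1}\sum_jw_{j,p-1}b_j=z^pb
$$
is a system of $d$ forms of degree $p$ in $pd+1$ unknowns over $K^p=k((t^p))$. It has a non-trivial solution, by the theorems of Lang and Nagata (\cite{La}, \cite{Na}). Injectivity of the $p$-map gives $z\neq 0$, and then $\Psi(\omega/z)=b$.
\end{proof}

\begin{proposition}
\label{solution}
For each flat $\theta\in\g\otimes K$ there are $f\in X(R)$ and $\eta\in\g\otimes R$ such that $df/dt=\theta(f)=\eta(f)$. The stabilizer $\g_f\subset\g\otimes K$ contains $\theta-\eta$, and is stable under $\partial+\ad\eta$.
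\end{proposition}

\begin{proof}
The derivation $\delta=\partial+\theta$ of $X\otimes K$ satisfies $\delta^p=0$ and $\delta(t)=1$. So it is a descent datum for $K^p\subset K$, and defines a twisted form of $X$ over $K^p$ (compare \cite{ST}, Section 3). A smooth projective separably rationally connected variety over $k((t^p))$ has a rational point. This follows from \cite{dJS} and Greenberg's approximation theorem, see \cite{CT}, Th\'eor\`eme 7.5. We obtain $f\in X(K)$ whose ideal is $\delta$-stable, which means $df/dt=\theta(f)$.

By properness $f\in X(R)$, and by transitivity $df/dt$ lifts to some $\eta\in\g\otimes R$. Differentiating $y(f)=0$ shows that $\partial(y)+[\eta,y]\in\g_f$ for each $y\in\g_f$.
\end{proof}

Taking $\theta=t^{-1}s$, we recover the fact from \cite{KW} that \emph{each toral vector $s$ has a zero}, namely $f(0)$.

\section{Central extensions}
\label{Central}

Our first application concerns the extension $\gh$ of $\gb$. A \emph{commutator of length $p$} is an expression $[y_1,[y_2,\ldots,[y_{p-1},y_p]]]$. For $D\in\gh$, write $\fr d_l$ for the span of all $[y_1,\ldots,[y_i,D]]$ with $0\leq i\leq l$ and $y_j\in\gh$.

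\begin{proposition}
\label{residue}
Let $D\in\gh$ with $D^p=0$. Let $\xi\in\gt$ be toral or $p$-nilpotent, and suppose $[\xi,D]^p=\kappa^p$ for some $\kappa\in k$. Assume that a commutator of length $p$ vanishes whenever
\begin{enumerate}
\item at least five of its entries lie in $\fr d_1$; or
\item its entries lie in $\fr d_{l_1},\ldots,\fr d_{l_p}$, with $l_1+\ldots+l_p<2p$.
\end{enumerate}
Then $\kappa=0$.
\end{proposition}

\begin{proof}
By \eqref{flat examples} there is a flat $\xi(t)\in\gt\otimes R$ with $\xi(0)=\xi$. Applying \eqref{projector}, we get a horizontal vector
$$
D(t)=D-t[\xi,D]+\ldots,
$$
where the coefficient of $t^l$ lies in $\fr d_l$. Jacobson's formula and (2) show that $Q=D(t)^p+\kappa^pt^p$ is divisible by $t^{2p}$. Hence the series
$$
\hat\theta=\xi(t)+t^{-2}D(t)+\sum_{i\geq 1}t^{-p^i-1}Q^{p^{i-1}}
$$
converges in $\gh\otimes K$, and its polar part is $t^{-2}D-t^{-1}[\xi,D]$. By \eqref{curvature}, its $p$-curvature is the scalar $-\kappa^pt^{-p}$. So its image in $\gb\otimes K$ is flat, and has a flat lift $\theta\in\g\otimes K$ by Lemma \ref{lifting}. Let $\tilde\theta\in\gt\otimes K$ be the vector over $\theta$ and $\hat\theta$. It also has $p$-curvature $-\kappa^pt^{-p}$.

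Choose $f$ and $\eta$ as in Proposition \ref{solution}, and a lift $\tilde\eta\in\gt\otimes R$. Then $y=\tilde\theta-\tilde\eta$ lies in $\gt_f$. It acts on $V\otimes K$ as $t^{-2}D-t^{-1}[\xi,D]+z$, with $z$ regular. By Jacobson's formula and (1), the endomorphism $y^p+\kappa^pt^{-p}$ has a pole of order at most $8$. According to \eqref{eigenvalue}, it has the eigenvalue $(\lambda_f(y)+\kappa t^{-1})^p$. Since $p>8$, we conclude
$$
\lambda_f(y)\equiv-\kappa t^{-1}\mod R.
$$
The operator $\partial+\tilde\theta$ induces a connection on $f^*\shL\otimes K$. With respect to an $R$-basis of $f^*\shL$ it reads $\partial+a$, where $a\equiv\lambda_f(y)$ modulo $R$. Its $p$-curvature is
$$
a^p+\partial^{p-1}(a)\equiv(\kappa-\kappa^p)t^{-p}\mod R.
$$
Comparing with $-\kappa^pt^{-p}$, we get $\kappa=0$.
\end{proof}

\begin{corollary}
\label{semisimple}
The Lie algebra $\gb$ is semisimple.
\end{corollary}

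\begin{proof}
Let $\fr a\subset\gh$ be the preimage of a commutative ideal. Any iterated commutator with three entries from $\fr a$ vanishes. So the $p$-map on $\fr a$ is semilinear, with scalar values, and its kernel $\fr a_0$ is a complement to the scalars. Since $\gt$ is spanned by toral and $p$-nilpotent vectors, the proposition shows that $\fr a_0$ is an ideal. It consists of nilpotent endomorphisms of the simple module $V$, hence vanishes.
\end{proof}

\section{Quotients of small dimension}
\label{Small}

Two simple Lie algebras need a separate treatment. The first is $\sltwo$, with its usual basis $e,h,e'$ satisfying $[e,e']=h$ and $[h,e]=2e$.

\begin{proposition}
\label{sl2}
Suppose that $X$ has Picard number one and $n\geq 2$. For each surjection $\g\to\sltwo$, the map $\g_x\to\sltwo$ is surjective for general $x$.
\end{proposition}

\begin{proof}
Write $\fr h_x$ for the image of $\g_x$. Its dimension is lower semicontinuous. Suppose first that $\dim(\fr h_x)\leq 1$ for all $x$. The vector $-t^{-1}h$ has a flat lift, and $t^2e$ is horizontal for it. So $\bar\theta=t^{-3}e-t^{-1}h$ has a flat lift, by Lemma \ref{lifting}. Choose $f$ and $\eta$ for this lift, and let $a\in R$ be the coefficient of $e'$ in the image $\bar\eta$. Then $\fr h_f$ is spanned by
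$$
Y=t^3(\bar\theta-\bar\eta)=Ae+Bh+Ce',
$$
where $A\equiv 1$ and $B\equiv-t^2$ modulo $t^3$, and $C=-t^3a$. Moreover $\partial(Y)+[\bar\eta,Y]=\mu Y$ for some $\mu\in R$. The value $q=B^2+AC$ of the invariant quadratic form thus has $\partial(q)=2\mu q$. So $q$ is zero, or its order is divisible by $p$. Since $q\equiv t^4-t^3a$ modulo $t^5$, we get $a\equiv t$ modulo $t^2$. Now the coefficient of $h$ in $\partial(Y)+[\bar\eta,Y]-\mu Y$ is $-3t$ modulo $t^2$, contradiction.

Suppose next that $\fr h_x$ is two-dimensional for general $x$, hence a Borel subalgebra $\fr b_{\phi(x)}$. The rational map $\phi\colon X\dashrightarrow\PP^1$ is non-constant by equivariance, so $H=\phi^*\O(1)$ is ample. Each point $(x,b)$ in the closure of the graph has $\fr h_x\subset\fr b_b$. If $\fr h_x\neq 0$, there are at most two such $b$, so $\phi$ is defined at $x$ by Zariski's Main Theorem. Let $y\in\g$ be a vector with image $\bar y\neq 0$. Its zero scheme lies in the domain of $\phi$ and has finite image, so it is finite.

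Consider the vector bundle $E=\{(b,y)\in\PP^1\times\g\mid\bar y\in\fr b_b\}$, and the open sets $\Sigma'\subset\Sigma$ and $E'\subset E$ where $\bar y\neq 0$. The map $\Sigma'\to E'$ induced by $\phi$ is proper with finite fibers. Both sides have dimension $\dim(\g)$, so it is finite and surjective. Take a general section $\sigma$ of a very ample power of $H$. Its norm is a non-zero section of some $\O(m)$ on $E'$, invariant under scaling of $y$. It extends to $E$, because $E\smallsetminus E'$ has codimension two, and therefore comes from $\PP^1$. So it vanishes only over finitely many points of $\PP^1$. But the zero set of $\sigma$ in $\Sigma'$ dominates $\PP^1$, because $n\geq 2$. This is a contradiction.
\end{proof}

The second is the \emph{Witt algebra} $W(1)=\Der(k[x]/(x^p))$. It has the basis $e_i=x^{i+1}d/dx$, $-1\leq i\leq p-2$, with $[e_i,e_j]=(j-i)e_{i+j}$. We filter it by the spans $W_{(i)}$ of the $e_j$, $j\geq i$.

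\begin{proposition}
\label{witt}
For each surjection $\g\to W(1)$, the map $\g_x\to W(1)$ is surjective for general $x$.
\end{proposition}

\begin{proof}
Again write $\fr h_x$ for the image. The vectors $e_{p-2},e_{p-4},e_{p-6}$ commute and are killed by the $p$-map, and $t^{-j}e_j$ is horizontal for $t^{-1}e_0$. None of the integers $-6,-7,-8$ is congruent to $-1$. Applying Lemma \ref{lifting} three times, we see that
$$
\bar\theta=t^{-4}e_{p-2}+t^{-3}e_{p-4}+t^{-2}e_{p-6}+t^{-1}e_0
$$
has a flat lift. Choose $f$ and $\eta$, and set $Y=t^4(\bar\theta-\bar\eta)$. The vectors $(\partial+\ad\bar\eta)^i(Y)$ are regular and lie in $\fr h_f$. Each bracket lowers the filtration by at most one. So for $i=0,1,2,3$ their values at $t=0$ have the respective leading terms $e_{p-2}$, $e_{p-4}$, $2e_{p-6}$ and $6e_0$. Consequently $\dim(\fr h_x)\geq 4$ for general $x$.

By equivariance, the general $\fr h_x$ is not contained in $W_{(0)}$. Such subalgebras have dimension at most three, or equal $W(1)$ (\cite{PSt}, Lemma 2.2; compare \cite{ST}). Indeed, the associated graded algebra contains $e_{-1}$, so it is spanned by $e_{-1},\ldots,e_j$ for some $j$. If $j\geq 2$, these vectors generate $W(1)$.
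\end{proof}

\begin{corollary}
\label{not small}
If $X$ has Picard number one and $n\geq 2$, then $\gb$ is not isomorphic to $0$, $\sltwo$ or $W(1)$.
\end{corollary}

\begin{proof}
Otherwise $\gt_x\to\gh$ is surjective for general $x$. Then the kernel of $V\to\shL(x)$ is a submodule, so $V$ is one-dimensional. Its character restricts to $\lambda_x$, contradicting Lemma \ref{no linear form}.
\end{proof}

\section{Filtrations}
\label{Filtrations}

Write $O(m)=k[x_1,\ldots,x_m]/(x_1^p,\ldots,x_m^p)$. We need the following results from the structure theory of modular Lie algebras. The first is due to Block \cite{Bl}. The second is the classification theorem of Block, Wilson, Strade and Premet \cite{PS}, together with the description of the algebras of Cartan type and their derivations (\cite{Sk} and \cite{St}, Chapters 6 and 7).

\begin{theorem}
\label{classification}
\leavevmode
\begin{enumerate}
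\item Each minimal ideal of a semisimple Lie algebra has the form $\fr a=S\otimes O(m)$ with $S$ simple, and $\Der(\fr a)=(\Der(S)\otimes O(m))\rtimes\Der(O(m))$.
\item A simple Lie algebra $S$ that is not classical is of Cartan type. Thus it is a subalgebra in some Witt algebra $W(l;\underline n)$ of special derivations of a divided power algebra $O(l;\underline n)$, and $\operatorname{gr}(S)$ contains $\mathrm X(l;\underline n)^{(2)}$ for some type $\mathrm X\in\{W,S,H,K\}$. For type $K$ one may take $S$ graded. Each derivation of $S$ is induced by a derivation of the algebra $O(l;\underline n)\simeq O(|\underline n|)$.
\end{enumerate}
\end{theorem}

Let $\fr q$ be a semisimple restricted Lie algebra, with minimal ideal $\fr a=S\otimes O(m)$. Set $N=m$ if $S$ is classical, and $N=m+|\underline n|$ otherwise. Then $\fr q$ acts on $O=O(N)$ by derivations. Write $\fr m\subset O$ for the maximal ideal.

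\begin{lemma}
\label{filtration}
Suppose $N\geq 1$. There is a non-zero $c\in\fr a$ with the following property. Let $s\in\fr q$ be toral, and for $N=1$ assume $s(\fr m)\subset\fr m$. Then there are an integer $d\geq p-1$ and a descending filtration $F^i\subset\fr q$, $i\in\ZZ$, with
$$
F^0=\fr q,\quad F^{d+1}=0,\quad[F^i,F^j]\subset F^{i+j-1},\quad[s,F^i]\subset F^i,\quad c\in F^{d-2}.
$$
In particular $(\ad c^s)^2=0$.
\end{lemma}

\begin{proof}
Set $\fr w=\Der(\fr a)$ if $S$ is classical, and $\fr w=\Der(O)$ otherwise. In both cases $\fr w$ contains $\Der(\fr a)$, and is an $O$-module whose bracket obeys the Leibniz rule. We claim that $\fr a$ contains a non-zero vector $c\in\fr m^{N(p-1)-2}\fr w$.

For classical $S$, take a vector of $S$ times a generator of the socle of $O(m)$. For Cartan type, the same multiplication reduces us to $m=0$. Let $x^{(\tau)}$ be the top monomial of $O(l;\underline n)$. According to the type, choose $c\in S$ with leading term
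$$
x^{(\tau)}\partial_1,\qquad D_{12}(x^{(\tau)}),\qquad D_H(x^{(\tau-\epsilon_1)}),\qquad D_K(x^{(\tau-\epsilon_1)}),
$$
homogeneous in the last case. Its coefficients involve only the monomials $x^{(\tau-a)}$ with $|a|\leq 2$. These lie in $\fr m^{N(p-1)-2}$, which proves the claim.

If $s(\fr m)\subset\fr m$, put $I=\fr m$ and $d=N(p-1)$. Otherwise some unit $u\in 1+\fr m$ is an eigenvector for $s$ with non-zero eigenvalue, and $u-1\notin\fr m^2$. The algebra $O$ is generated by $u$ and $N-1$ further eigenvectors. Multiplying these by powers of $u$ and subtracting constants, we make them invariant and nilpotent. Let $I$ be the ideal that they generate, and $d=(N-1)(p-1)$.

In both cases $s(I)\subset I$, $I^{d+1}=0$ and $\fr m^{N(p-1)-2}\subset I^{d-2}$. So $F^i=\fr a\cap I^i\fr w$ for $i\geq 1$ has the desired properties. Finally, the image of $(\ad c^s)^2$ lies in $F^{2d-6}=0$.
\end{proof}

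Now suppose that we have such a filtration on $\fr q=\gb$. Since $d\geq 10$, the subspace $F^{d-4}$ is commutative. Its vectors have $(\ad y)^3=0$, hence $y^{[p]}=0$. So for $i\geq d-4$, the nilpotent endomorphisms in the preimage of $F^i$ form a subspace $N^i\subset\gh$ that maps isomorphically to $F^i$.

\begin{lemma}
\label{automorphism}
We have $[\gh,N^{d-3}]\subset N^{d-4}$. For each $z\in N^{d-3}$, the map $1+\ad z$ is an automorphism of the restricted Lie algebra $\gh$.
\end{lemma}

\begin{proof}
We apply Proposition \ref{residue} to $D\in N^{d-3}$. Here $\fr d_l$ maps to $F^{d-3-l}$. Delete the outermost entry from a commutator as in (1) or (2). What remains maps to $F^i$, where
$$
i=4(d-4)-(p-2)\quad\text{or}\quad i=(p-1)(d-3)-(2p-1)-(p-2),
$$
respectively. Both integers exceed $d$. So what remains is a scalar, and the commutator vanishes. This gives the first assertion.

For $y\in\gh$, the vector $[z,[z,y]]$ is both scalar and nilpotent. Thus $(\ad z)^2=0$, and $1+\ad z$ respects brackets. The polynomial $w(\tau)=(y+\tau[z,y])^p$ has degree $<p$, because $[z,y]^p=0$. It satisfies $dw/d\tau=[z,w]$, and therefore equals $y^p+\tau[z,y^p]$. So $1+\ad z$ respects the $p$-map.
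\end{proof}

\section{Stabilizers of toral rank one}
\label{Rank one}

In this section and the next, we suppose that $\g\subset H^0(X,\Theta_X)$ and $n\geq 2$. We make the induction hypothesis that \emph{all transitive actions on Fano varieties of dimension $<n$ are standard}. Recall that $r$ is the maximal toral rank of a stabilizer.

\begin{lemma}
\label{picard}
If $X$ has Picard number at least two, then $r\geq 2$, and $\g$ has no minimal ideal $S\otimes O(m)$ with $m\geq 1$.
\end{lemma}

\begin{proof}
Let $X\to B$ be the contraction of an extremal ray. The action of $\g$ on $B$ and the actions of the stabilizers $\g_b$ on the fibers are transitive, hence standard. So every torus has a zero on $X$, and $r$ is the toral rank of $\g$. If $r\leq 1$, then $\g$ acts on $B$ via $\sltwo$, with nilpotent kernel. Thus $\g_b$ is solvable, which is absurd.

Let $\fr a=S\otimes O(m)$ be a minimal ideal, with $m\geq 1$. Its radical is non-zero and acts trivially on $B$. By minimality, $\fr a$ acts trivially on $B$, so it is an ideal in each $\g_b$. Then its radical acts trivially on each fiber, contradiction.
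\end{proof}

\begin{proposition}
\label{rank one}
We have $r\geq 2$.
\end{proposition}

\begin{proof}
Suppose $r\leq 1$. Then $X$ has Picard number one. By Corollaries \ref{semisimple} and \ref{not small}, the algebra $\gb$ is semisimple and non-zero. So $\g$ contains non-zero toral vectors. Each of them has a zero, hence $r=1$. We proceed in five steps.

\medskip
\emph{Step 1: Lemma \ref{filtration} applies to all toral vectors of $\gb$.}
By Lemma \ref{constant}, for each restricted module $W$ the dimension of $W^s$ is the same for all non-zero toral $s\in\g$. Let $\fr a=S\otimes O(m)$ be a minimal ideal of $\gb$. Some toral $s$ has non-zero image in the restricted closure of $\fr a$. It acts trivially on $\gb/\fr a$ and on $O(m)$, and non-trivially on $\fr a$. Hence the same holds for all non-zero toral $s$. In particular
\begin{equation}
\label{weights in ideal}
[s,\gb]\subset\fr a.
\end{equation}
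Moreover, the centralizer of $\fr a$ in $\gb$ is an ideal of toral rank zero, so it vanishes.

It remains to exclude that $m=0$ and $S$ is classical or $W(1)$. The algebras $\sltwo$ and $W(1)$ have only inner derivations, so Corollary \ref{not small} excludes them. Suppose $S$ is classical of rank at least two, and consider the $\FF_p$-plane spanned by two simple coroots. The restrictions of the roots have coordinates in $\{0,\pm1,\pm2\}$, except for type $G_2$, which has six pairs of roots. So the non-zero restrictions cut out at least one and at most eight of the $p+1$ lines in this plane. Thus $\dim(S^s)$ is not constant, contradiction.

Fix $c\in\fr a$ as in Lemma \ref{filtration}, and let $\hat c\in\gh$ be its nilpotent lift.

\medskip
\emph{Step 2: A family of ideals.}
Let $Y$ be the scheme of pairs $(x,s)$, where $s\in\fr k_x$ is toral and non-zero. It is smooth over $X$. Given such a pair, let $Z$ be the component of $X^s$ through $x$. The Fano fibers of $Z$ carry standard actions, in which the stabilizers act via algebras of toral rank zero. So these fibers are points, and $\Theta_Z$ is free. Hence $\gt_z^s$ does not depend on $z\in Z$. Neither does the restriction of $\lambda_z$, because $Z$ is projective and connected. It follows that $\fr k_x^s$ consists of those vectors in $\gt^s$ that vanish along $Z$ as sections of $\shA$. So it is a restricted ideal in $\gt^s$, and $\fr k_x^s/ks$ has toral rank zero.

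Let $\mathcal S$ be the scheme of toral vectors in $\gh$. It is smooth, and $\gh$ acts transitively on it. So the equivariant map $Y\to\mathcal S$ is smooth. Its image contains no scalars, by Step 1. Let $A$ be the reduced neutral component of the automorphism group of the restricted Lie algebra $\gh$. Consider the smooth morphism
$$
A\times Y\longrightarrow\mathcal S,\qquad(a,x,s)\longmapsto a(s),
$$
and the subsheaf $\shN\subset\gh\otimes\O_{A\times Y}$ generated by the images $a(\fr k_x^s)$. Let $\mathcal S'$ be the union of the components of $\mathcal S$ that meet the image of $Y$. Over a dense open set $U\subset\mathcal S'$, there is a smallest subbundle of $\gh\otimes\O_U$ whose pullback contains $\shN$. Write $\fr n_s$ for its fibers.

The vector fields from $\gh$ lift to vector fields on $A\times Y$ that preserve $\shN$, so this subbundle is $\gh$-stable. Since the morphism is smooth, we may shrink $U$ so that $\fr n_s$ is the sum of all $a(\fr k_x^{s'})$ with $a(s')=s$. Therefore $\fr n_s$ is a restricted ideal of $\gh^s$, it contains $s$, and the semisimple parts of its vectors lie in $ks$. In particular $1\notin\fr n_s$.

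\medskip
\emph{Step 3: There is a component $U_0\subset U$ with $\hat c^s\in\fr n_s$ for all $s\in U_0$.}
Let $\bar s\in\gb$ be a general point on a component of the scheme of non-zero toral vectors. It has $p$ toral lifts to $\gh$, and those in $\mathcal S'$ lie in $U$. It suffices to find one lift $s\in U$ with $\hat c^s\in\fr n_s$.

Choose the filtration $F^i$ for $\bar s$, and set $c_0=c^{\bar s}\in F^{d-2}$. By Lemma \ref{lifting}, the vector
$$
\bar\theta=t^{-2}c_0+t^{-1}\bar s
$$
has a flat lift to $\g\otimes K$. Choose $f$ and $\eta$. Let $\Lambda$ be the intersection of $\gh\otimes R$ with the image of $\fr k_f$, and $\Lambda_0\subset\gh$ be its reduction modulo $t$. By \eqref{eigenvalue}, all vectors of $\Lambda$ have determinant zero on $V$. So $\Lambda_0$ contains no non-zero scalar, and $\Lambda$ maps isomorphically onto a saturated submodule of $\gb\otimes R$. This submodule contains $t^2(\bar\theta-\bar\eta)$ and is stable under $\partial+\ad\bar\eta$. Hence the image of $\Lambda_0$ in $\gb$ contains
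$$
c_0\qquad\text{and}\qquad\bar s+[\bar\eta(0),c_0].
$$
Write $[\bar\eta(0),c_0]=[z,\bar s]+b$ with $z,b\in F^{d-3}$ and $[\bar s,b]=0$. Since $F^{d-3}$ is commutative, the semisimple part of the second vector is $(1+\ad z)(\bar s)$, and $(1+\ad z)(c_0)=c_0$.

By Lemma \ref{automorphism}, the inverse of $1+\ad z$ lifts to some $a\in A$. The restricted subalgebra $a(\Lambda_0)$ contains a toral lift $s$ of $\bar s$, and the nilpotent lift of $c_0$. By the same lemma, the latter is $\hat c^s$. Lift $s$ to a toral vector $s(t)\in a(\Lambda)$, and $\hat c^s$ to a vector $c(t)\in a(\Lambda)$ that commutes with $s(t)$. Over an algebraic closure of $K$, the vector $s(t)$ comes from a toral vector $s'\in\fr k_f$, and then $c(t)\in a(\fr k_f^{s'})$. Thus $s\in\mathcal S'$, hence $s\in U$, and $c(t)\in\fr n_{s(t)}$. Setting $t=0$ gives $\hat c^s\in\fr n_s$.

\medskip
\emph{Step 4: For $s\in U_0$, the subspace $\fr p_s=\fr n_s+[s,\gh]$ is an ideal complementary to the scalars.}
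The $\fr p_s$ form a $\gh$-stable subbundle. By equivariance, their intersection $J$ is an ideal. It contains $\hat c$, so its image in $\gb$ contains $\fr a$. From \eqref{weights in ideal} we get $[s,\gh]\subset J$. Hence $\fr p_s=\fr n_s+J$ is an ideal, and it does not contain $1$.

Let $I\subset\g$ be the preimage of $\fr a$. Choose a general point $(x,s)$ on a component of $Y$ lying over $U_0$, and let $Z$ be as in Step 2. We claim that $\g_x+I=\g$. For $z\in Z$, the subspace $\g_z+I=\g_z^s+I$ does not depend on $z$. If $Z$ is a point, it equals $\g$. Otherwise the rational map $z\mapsto\g_z+I$ from $X$ to a Grassmannian is defined and constant along a projective curve. Since $X$ has Picard number one, this map is constant. Linear forms on $\g/(\g_x+I)$ then give global $1$-forms, and the claim follows. The image of $\fr k_x$ lies in $\fr p_s$, so $\gh=k\oplus\fr p_s$.

\medskip
\emph{Step 5: The character $\chi_s\colon\gh\to k$ with kernel $\fr p_s$ and $\chi_s(1)=1$ is restricted.}
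The map $y\mapsto\chi_s(y^p)-\chi_s(y)^p$ is semilinear, and vanishes on $\gh^s=k\oplus\fr n_s$. Let $e$ be an eigenvector of $\ad s$ with non-zero eigenvalue. Then $e\in J$ and $e^p\in\gh^s$. The semisimple part of $e^p$ lies in $k+ks$ and commutes with $e$, so it is the scalar $\chi_s(e^p)$. It thus suffices to show that every vector of $J$ has determinant zero on $V$.

The eigenvalues of $s$ are constant on $U_0$, and include zero by \eqref{eigenvalue}. So the determinant vanishes on $J^s\subset\fr n_s$. We just saw that the vectors $e$ are $\ad$-nilpotent. Since $J$ is not nilpotent, Jacobson's version of Engel's Theorem (\cite{SF}, Section 1.3) provides some $y\in J^s$ whose semisimple part is a non-zero multiple of $s$. At this point, the projection from the total space of the bundle $(J^s)_{s\in U_0}$ to $J$ has surjective differential, because $J^s+[y,\gh]=J$. So the $J^s$ sweep out a dense subset of $J$, and the determinant vanishes on $J$.

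\medskip
For each $(x,s)\in Y$ over $U_0$, the character $\chi_s$ restricts to $\lambda_x$. These points $x$ fill a dense open set, and there are only finitely many restricted characters. This contradicts Lemma \ref{no linear form}.
\end{proof}

\section{Stabilizers of higher toral rank}
\label{Higher rank}

We keep the assumptions of the preceding section, so $r\geq 2$. Let $(x,y)\in\Sigma^\circ$ be general, and set $\fr t=\fr t_y$.

\begin{proposition}
\label{weights}
The weights of $\fr t$ on $\Theta_X(x)$ are non-zero, have multiplicity one, and are pairwise non-proportional.
\end{proposition}

\begin{proof}
Let $\fr u\subset\fr t$ be a subtorus of codimension at most one. Since $\fr u\neq 0$, the component of $X^{\fr u}$ through $x$ has dimension $<n$. Apply Theorem \ref{kw} to it. Let $\g(\fr u)\subset\g^{\fr u}$ be the ideal that acts trivially on the base, and $C(\fr u)$ be the fiber through $x$. Then $\fr t\subset\g(\fr u)$, and the action of $\g(\fr u)$ on $C(\fr u)$ is standard. The torus $\fr t$ has maximal dimension in the stabilizer of $x$, and acts on $C(\fr u)$ via $\fr t/\fr u$.

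Consequently $C(\fr t)$ is a point, so the component $Z\subset X^{\fr t}$ through $x$ has free tangent sheaf. In codimension one, $C(\fr u)$ is either a point, or a projective line on whose tangent space at $x$ the torus $\fr t$ acts non-trivially. So the non-zero weights have multiplicity one and are pairwise non-proportional. Moreover, $\Theta_X(x)$ is spanned by the tangent spaces of $Z$ and of the lines $C(\fr u)$. It remains to show that $Z$ is a point.

Let $\g_\alpha$ be the weight spaces for $\fr t$. Then
$$
I=\sum_{\alpha\neq 0}\big(\g_\alpha+[\g_\alpha,\g_{-\alpha}]\big)
$$
is the smallest ideal such that $\fr t$ acts trivially on $\g/I$. By Lemma \ref{constant}, it does not depend on $(x,y)$. For $\fr u=\Ker(\alpha)$ we have $\g_{\pm\alpha}\subset\g(\fr u)$. So $[\g_\alpha,\g_{-\alpha}]$ is tangent to $C(\fr u)$ and has weight zero, hence vanishes at $x$. Thus $\fr q_x=\g_x+I=\g_x^{\fr t}+I$ has codimension $\dim(Z)$ in $\g$.

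For $z\in Z$ we have $\g_z^{\fr t}=\g_x^{\fr t}$, so $\fr q_x\subset\fr q_z$. The same inclusion holds for $z$ on a line $C(\fr u)$. Indeed, the ideal $I\cap\g(\fr u)$ acts non-trivially on this line, hence transitively, and so $\g_x^{\fr t}\subset\g(\fr u)\subset\fr q_z$. Since $\dim(\fr q_z)$ is maximal at the general point, these inclusions are equalities.

So the fiber through $x$ of the rational map $z\mapsto\fr q_z$ contains $Z$ and all the lines. As $x$ is general, the reduced fiber is smooth at $x$, and therefore has dimension $n$. Thus the map is constant. From $H^0(X,\Omega^1_X)=0$ we get $\fr q_x=\g$.
\end{proof}

It follows that $\g_x+[y,\g]=\g$. So $\Sigma\to\g$ is dominant, and $r$ is the toral rank of $\g$.

\begin{proposition}
\label{minimal ideals}
Each minimal ideal $\fr a\subset\g$ is a classical simple Lie algebra.
\end{proposition}

\begin{proof}
For non-zero toral $s\in\fr t$, let $X_s$ be the component of $X^s$ through $x$. The torus $\fr t$ acts trivially on the base of its fibration, and has no weight zero at $x$. So $X_s$ is Fano, and the action of $\g^s$ on it is standard. Since $r\geq 2$, the tangent spaces of the $X_s$ span $\Theta_X(x)$. The component of a vector $v(x)$, $v\in\g$, in the tangent space of $X_s$ is $v^s(x)$. We shall use that a fixed non-zero $v\in\g$ cannot vanish at the general point $x$.

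If $\fr a$ is commutative, then $\fr a^s$ acts trivially on each $X_s$. So $\fr a\subset\g_x$, contradiction. Hence $\g$ is semisimple, and $\fr a=S\otimes O(m)$. Let $N$ be as in Section \ref{Filtrations}; we have to show $N=0$.

If $N\geq 2$, take $c$ as in Lemma \ref{filtration}. Almost classical algebras contain no sandwich, so $c^s$ acts trivially on each $X_s$. Thus $c\in\g_x$, contradiction. If $\fr a=W(1)$, some non-zero toral $s\in\fr t$ centralizes $\fr a$. Then $\fr a$ is a non-classical simple ideal in $\g^s$, so it acts trivially on $X_s$. This is again a contradiction.

There remains the case $\fr a=S\otimes O$, with $S$ classical and $O=O(1)$. If $r\geq 3$, or if $\fr t$ preserves the maximal ideal of $O$, then each weight vanishes on some non-zero toral $s\in\fr t$ that preserves this ideal. The argument with $c$ then applies. So suppose $r=2$, and that $\fr t$ does not preserve the maximal ideal. By additivity of toral rank, $S=\sltwo$ and the centralizer of $\fr a$ vanishes. Thus $\g=\fr a\rtimes\fr e$ with $\fr e\subset\Der(O)$.

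Write $O=k[u]/(u^p-1)$, such that some toral $s_1\in\fr t$ acts as $u\,d/du$. Then $\fr a=\fr a^{s_1}\otimes O$. So we may assume that $\fr t$ is spanned by $h$ and $u\,d/du$. The vectors $eu^j$, $hu^j$ and $e'u^j$ form a basis of $\fr a$, with pairwise different weights. The commutative ideal $hO\subset\g^h$ acts trivially on $X_h$, so $hO\subset\g_x$. By Proposition \ref{weights}, one of $e,e'$ lies in $\g_x$, say $e$. Since $\fr a\not\subset\g_x$, we obtain
$$
\fr a\cap\g_x=hO+eO.
$$
By Lemma \ref{picard}, $X$ has Picard number one. We claim that $\g_x\to\fr e$ is surjective. The cokernel is a quotient of $\Theta_X(x)^h$. If it is non-zero, then $X_h=\PP^1$. This gives a surjection $\g\to\fr e\to\sltwo$ under which $\g_x$ maps to a Borel subalgebra. As $\fr e$ has at most one such quotient, this contradicts Proposition \ref{sl2}.

Let $\tilde{\fr a}\subset\gt$ be the preimage of $\fr a$. Write $e_j,e'_j$, and $h_j$ for $j\neq 0$, for the weight vectors in $\tilde{\fr a}$ lifting our basis. The scalars $[h_j,h_{-j}]$ are killed by $\lambda_x$, so they vanish. Applying $\ad h_1$ to $[e_j,e'_{-j-1}]=h_{-1}$ shows that $h_0=[e_j,e'_{-j}]$ does not depend on $j$. Hence $\fr a'=[\tilde{\fr a},\tilde{\fr a}]$ maps isomorphically to $\fr a$.

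The scalar component of $v^{[p]}\in\fr a'\oplus k$ is a semilinear function of $v\in\fr a'$. It vanishes on the $e_j$, because $\lambda_x(e_j)=0$. As $x$ varies, the derived algebras $eO$ of $\fr a\cap\g_x$ span $\fr a$, by equivariance. So $\fr a'$ is a restricted ideal, and $\lambda_x(h_0)=\lambda_x(h_1)^p=0$. Thus $\lambda_x$ vanishes on $\fr a'\cap\gt_x$. Since $\gt=\gt_x+\fr a'$, it extends to a restricted character of $\gt$. There are only finitely many of these, contradicting Lemma \ref{no linear form}.
\end{proof}

\section{Structure results}
\label{Structure}

We now come to the main results. Recall that $k$ is algebraically closed of characteristic $p\geq 11$.

\begin{theorem}
\label{fano}
Every transitive action of a restricted Lie algebra $\g$ on a smooth Fano variety $X$ is standard. In particular, $X$ is a flag variety.
\end{theorem}

\begin{proof}
We may assume $\g\subset H^0(X,\Theta_X)$, and proceed by induction on $n=\dim(X)$. The case $n=0$ is trivial. For $n=1$ we have $\g=\sltwo$, because each proper subalgebra has a zero on $\PP^1$.

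Suppose $n\geq 2$. By Proposition \ref{minimal ideals}, the sum $\fr s$ of the minimal ideals is a direct sum of classical simple algebras. Its centralizer vanishes, so $\fr s\subset\g\subset\Der(\fr s)=\Lie(G)$ for some adjoint group $G$. Note that $G$ preserves $\g$.

Let $x$ and $\fr t$ be as in Proposition \ref{weights}. Then $\g^{\fr t}\subset\g_x$, and $\fr t=\g\cap\Lie(T)$ for some maximal torus $T\subset G$. So $\g_x$ is the sum of $\fr t$ and certain root spaces. The corresponding set of roots is closed, because the structure constants are non-zero modulo $p$. By Proposition \ref{weights}, it contains at least one root from each pair $\pm\alpha$. Thus $\g_x=\g\cap\Lie(P)$ for a smooth parabolic subgroup $P$.

There are finitely many conjugacy classes of such subalgebras. Each is a closed subvariety $G/P$ in a Grassmannian, because the normalizer of $\g\cap\Lie(P)$ in $\Lie(G)$ is $\Lie(P)$. So $x\mapsto\g_x$ defines a morphism $X\to G/P$ between varieties of the same dimension. It is $\g$-equivariant, and $\g$ is transitive on $G/P$. Hence it is \'etale. Since $G/P$ is simply connected, it is an isomorphism.
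\end{proof}

\begin{theorem}
\label{main}
Let $X$ be a smooth projective variety whose tangent sheaf is globally generated. Then $X\simeq G/P\times M$, where $G/P$ is a flag variety and $\Theta_M$ is free.
\end{theorem}

\begin{proof}
Let $\pi\colon X\to M$ be the fibration from Theorem \ref{kw}, and $\g$ be the kernel of $H^0(X,\Theta_X)\to H^0(M,\Theta_M)$. We saw in Section \ref{Transitive} that $\Theta_M$ is free, and that $\g$ is transitive on each fiber. So $x\mapsto\g_x$ is a morphism $\gamma$ from $X$ to a Grassmannian of subspaces in $\g$.

By Theorem \ref{fano}, it maps each fiber isomorphically onto the variety of preimages of the parabolic subalgebras of some type, in some almost classical quotient of $\g$. The kernel of such a quotient is an intersection of annihilators of composition factors of the $\g$-module $\g$. So there are only finitely many such varieties. They all have the same dimension, and their union $\gamma(X)$ is irreducible. Hence all fibers have the same image $G/P$. The morphism $(\gamma,\pi)\colon X\to G/P\times M$ between smooth $M$-schemes is an isomorphism on all fibers, and therefore an isomorphism.
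\end{proof}

\section{An example}
\label{Example}

We close by showing that Theorem \ref{main} fails for $p=2$. Let $E$ be a supersingular elliptic curve, with a non-zero vector field $\delta$. Choose a cocycle $a_{ij}$ for a non-zero class in $H^1(E,\O_E)$, with respect to an affine open covering $U_i$. Both Frobenius and $\delta$ annihilate this class, so
$$
a_{ij}^2=b_i+b_j\qquad\text{and}\qquad\delta(a_{ij})=c_i+c_j
$$
for suitable regular functions $b_i$ and $c_i$. Glue the surfaces $U_i\times\PP^1$ via $x_j=x_i+a_{ij}$. The result is Atiyah's ruled surface $X\to E$, attached to the non-split extension of $\O_E$ by itself. The formulas
$$
\frac{\partial}{\partial x_i},\qquad(x_i^2+b_i)\frac{\partial}{\partial x_i},\qquad\delta+c_i\frac{\partial}{\partial x_i}
$$
define three global vector fields, and these generate $\Theta_X$. A product decomposition as in Theorem \ref{main} would trivialize the ruling. This is impossible, because the extension is indecomposable.

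\begin{thebibliography}{BMS}

\bibitem[Bl]{Bl}
R.\ Block: Determination of the differentiably simple rings with a minimal ideal. Ann.\ of Math.\ 90 (1969), 433--459.

\bibitem[BR]{BR}
A.\ Borel, R.\ Remmert: \"Uber kompakte homogene K\"ahlersche Mannigfaltigkeiten. Math.\ Ann.\ 145 (1962), 429--439.

\bibitem[BMS]{BMS}
M.\ Brion, M.\ Maccan, S.\ Srimathy: Complete homogeneous varieties over a field. Preprint, arXiv:2610.21497.

\bibitem[CT]{CT}
J.-L.\ Colliot-Th\'el\`ene: Vari\'et\'es presque rationnelles, leurs points rationnels et leurs d\'eg\'en\'erescences. In: Arithmetic geometry, Lecture Notes in Math.\ 2009, pp.\ 1--44. Springer, Berlin, 2011.

\bibitem[De]{De}
O.\ Debarre: Vari\'et\'es rationnellement connexes. S\'eminaire Bourbaki, Exp.\ 905. Ast\'erisque 290 (2003), 243--266.

\bibitem[dJS]{dJS}
A.\ J.\ de Jong, J.\ Starr: Every rationally connected variety over the function field of a curve has a rational point. Amer.\ J.\ Math.\ 125 (2003), 567--580.

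\bibitem[Go]{Go}
F.\ Gounelas: The first cohomology of separably rationally connected varieties. C.\ R.\ Math.\ Acad.\ Sci.\ Paris 352 (2014), 871--873.

\bibitem[GHS]{GHS}
T.\ Graber, J.\ Harris, J.\ Starr: Families of rationally connected varieties. J.\ Amer.\ Math.\ Soc.\ 16 (2003), 57--67.

\bibitem[Hu]{Hu}
J.\ Humphreys: Algebraic groups and modular Lie algebras. Mem.\ Amer.\ Math.\ Soc.\ 71 (1967).

\bibitem[KW]{KW}
A.\ Kanemitsu, K.\ Watanabe: Projective varieties with nef tangent bundle in positive characteristic. Compos.\ Math.\ 159 (2023); arXiv:2012.09419.

\bibitem[Ka]{Ka}
N.\ Katz: Nilpotent connections and the monodromy theorem. Publ.\ Math.\ IH\'ES 39 (1970), 175--232.

\bibitem[La]{La}
S.\ Lang: On quasi algebraic closure. Ann.\ of Math.\ 55 (1952), 373--390.

\bibitem[MS]{MS}
V.\ Mehta, V.\ Srinivas: Varieties in positive characteristic with trivial tangent bundle. Compos.\ Math.\ 64 (1987), 191--212.

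\bibitem[Na]{Na}
M.\ Nagata: Note on a paper of Lang concerning quasi algebraic closure. Mem.\ Coll.\ Sci.\ Univ.\ Kyoto Ser.\ A 30 (1957), 237--241.

\bibitem[PSt]{PSt}
A.\ Premet, D.\ Stewart: Classification of the maximal subalgebras of exceptional Lie algebras over fields of good characteristic. J.\ Amer.\ Math.\ Soc.\ 32 (2019), 965--1008.

\bibitem[PS]{PS}
A.\ Premet, H.\ Strade: Simple Lie algebras of small characteristic VI. Completion of the classification. J.\ Algebra 320 (2008), 3559--3604.

\bibitem[RS]{RS}
D.\ R\"ossler, S.\ Schr\"oer: Varieties with free tangent sheaves. Preprint, arXiv:2503.12585.

\bibitem[Sa]{Sa}
C.\ Sancho de Salas: Complete homogeneous varieties: structure and classification. Trans.\ Amer.\ Math.\ Soc.\ 355 (2003), 3651--3667.

\bibitem[ST]{ST}
S.\ Schr\"oer, N.\ Tziolas: The structure of Frobenius kernels for automorphism group schemes. Algebra Number Theory 17 (2023), 1637--1680.

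\bibitem[Se]{Se}
G.\ Seligman: Modular Lie algebras. Springer, New York, 1967.

\bibitem[Sk]{Sk}
S.\ Skryabin: Modular Lie algebras of Cartan type over algebraically non-closed fields I. Comm.\ Algebra 19 (1991), 1629--1741.

\bibitem[St]{St}
H.\ Strade: Simple Lie algebras over fields of positive characteristic I. Structure theory. De Gruyter, Berlin, 2004.

\bibitem[SF]{SF}
H.\ Strade, R.\ Farnsteiner: Modular Lie algebras and their representations. Marcel Dekker, New York, 1988.

\bibitem[TW]{TW}
Y.\ Takahashi, K.\ Watanabe: Fano 4-folds with nef tangent bundle in positive characteristic. Preprint, arXiv:2210.17055.

\end{thebibliography}

\end{document}
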